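\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,latexsym,times,amsmath,mathtools,bm}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bfa}{{\bm{a}}}
\newcommand{\bfb}{{\bm{b}}}
\newcommand{\bfc}{{\bm{c}}}
\newcommand{\bfD}{{\bm{D}}}
\newcommand{\bfe}{{\bm{e}}}
\newcommand{\bfF}{{\bm{F}}}
\newcommand{\bfk}{{\bm{k}}}
\newcommand{\bft}{{\bm{t}}}
\newcommand{\bfu}{{\bm{u}}}
\newcommand{\bfv}{{\bm{v}}}
\newcommand{\bfw}{{\bm{w}}}
\newcommand{\bfx}{{\bm{x}}}
\newcommand{\bfzero}{{\bm{0}}}
\newcommand{\GG}{\mathcal G}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\bc}{\beta_{\mathrm c}}
\DeclareMathOperator{\curl}{curl}
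\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\nn}{|{\mskip-2mu}|{\mskip-2mu}|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks

\begin{document}

\title{Arbitrarily many fully localised solitary water waves\\ on Beltrami flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{fully localised solitary wave} is a steady three-dimensional water wave whose surface flattens out in all horizontal directions. Groves \& Wahl\'{e}n obtained two such waves on Beltrami flows ($\curl\bfu=\alpha\bfu$), for $|\alpha|<\frac12\pi$ and large surface tension, by perturbing the first two lump solutions of the KP-I equation. We obtain a smooth wave from a lump of every order, so that the number of distinct waves with a common velocity tends to infinity in the small-amplitude limit; this conclusion is also new for irrotational flows. The result holds for $|\alpha|<\pi$ and down to the exact value of the surface tension at which resonance with periodic waves sets in. The main ingredient is a proof of the conjectured nondegeneracy of the higher lumps: the linearisation at the $k$th lump has a $2k$-dimensional kernel, which consists of odd functions.
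\end{abstract}

\section{Introduction}

\subsection{The hydrodynamic problem}

We study steady gravity-capillary waves on a layer of inviscid, incompressible fluid whose velocity $\bfu$, measured relative to the wave, is a \emph{Beltrami field}: its curl is a constant multiple $\alpha\bfu$ of itself. In dimensionless variables the fluid fills the region $D_\eta=\{(x,y,z)\colon -1<z<\eta(x,y)\}$, and the governing equations are
\begin{alignat}{2}
&\curl\bfu=\alpha\bfu,\qquad \Div\bfu=0 &&\mbox{in $D_\eta$,} \label{B1}\\
&u_3=0 &&\mbox{at $z=-1$,} \label{B2}\\
&u_3=\bfu_{\mathrm h}\cdot\nabla\eta &&\mbox{at $z=\eta$,} \label{B3}\\
&\tfrac12|\bfu|^2+\eta-\beta\,\nabla\cdot\frac{\nabla\eta}{(1+|\nabla\eta|^2)^{\frac12}}=\tfrac12|\bfc|^2\qquad\quad &&\mbox{at $z=\eta$.} \label{B4}
\end{alignat}
Here $\beta>0$ is the Bond number, $\bfc=(c_1,c_2)$ is the wave velocity, $\nabla=(\partial_x,\partial_y)$ and $\bfu_{\mathrm h}=(u_1,u_2)$. A flat surface carries the laminar flow
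$$\bfu^\star=c_1(\cos\alpha z,-\sin\alpha z,0)+c_2(\sin\alpha z,\cos\alpha z,0),$$
and a \emph{fully localised solitary wave} is a solution with $\eta\neq0$ for which $\eta$ and $\bfu-\bfu^\star$ vanish as $\bfx=(x,y)$ tends to infinity. We call a function \emph{even} or \emph{odd} according to its parity under $\bfx\mapsto-\bfx$, and interpret formulae at $\alpha=0$ by continuity.

For irrotational flows ($\alpha=0$) with $\beta>\frac13$ the first existence proofs, by Groves \& Sun \cite{GS} and Buffoni \emph{et al.} \cite{BGSW}, were variational. Gui \emph{et al.} \cite{GLLWY} later constructed a wave close to the classical lump solution of the KP-I equation, and pointed to the nondegeneracy of the higher lumps as a route to further waves. The three-dimensional theory for Beltrami flows began with the doubly periodic waves of Lokharu, Seth \& Wahl\'{e}n \cite{LSW} (see Hilder, To \& Wahl\'{e}n \cite{HTW} for a global theory). The work closest to ours is that of Groves \& Wahl\'{e}n \cite{GW}, who found two fully localised waves for $|\alpha|<\frac12\pi$ and sufficiently large $\beta$; a parallel result for the full-dispersion KP-I equation is due to Ehrnstr\"{o}m \& Groves \cite{EG}. In this paper we replace `two' by `arbitrarily many', enlarge the ranges of $\alpha$ and $\beta$ to their natural limits and quantify the error.

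\subsection{Heuristics}

Linear waves with wave vector $\bfk\neq\bfzero$ exist when
\begin{equation}
g(\bfk)\coloneqq 1+\beta|\bfk|^2-|\bfc|^2\big(\mathtt{c}(|\bfk|^2)\cos^2\!\varphi+\alpha\sin\varphi\cos\varphi\big) \label{g}
\end{equation}
vanishes, where $\varphi$ is the angle from $\bfc$ to $\bfk$ and
\begin{equation}
\mathtt{c}(\mu)=\sqrt{\mu-\alpha^2}\coth\sqrt{\mu-\alpha^2}=1+2\sum_{n=1}^\infty\frac{\mu-\alpha^2}{\mu-\alpha^2+n^2\pi^2}. \label{c}
\end{equation}
The minimum of $g$ on the circle $|\bfk|^2=\mu$ is $1+\beta\mu-|\bfc|^2\Lambda(\mu)$, where $\Lambda=\frac12(\mathtt{c}+\sqrt{\mathtt{c}^2+\alpha^2})$. For $|\alpha|<\pi$ we set
$$c_0^2=\frac1{\Lambda(0)}=\frac2\alpha\tan\tfrac12\alpha,\qquad \bfc_0=c_0(\cos\tfrac12\alpha,-\sin\tfrac12\alpha)$$
and
\begin{equation}
\beta_0=c_0^2\Lambda'(0)=\frac{\alpha\cosec\alpha-\cos\alpha}{2\alpha^2},\qquad
\bc=\sup_{\mu>0}\frac{c_0^2\Lambda(\mu)-1}{\mu}\geq\beta_0. \label{betac}
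\end{equation}
When $\beta>\bc$ there are no linear waves with speed less than $c_0$. The choice
\begin{equation}
\bfc=(1-\varepsilon^2)\bfc_0 \label{speed}
\end{equation}
and the long-wave scaling $\eta(x,y)=\varepsilon^2\zeta(\varepsilon x,\varepsilon^2y)$ then lead formally (see \cite{GW}) to the KP-I equation
\begin{equation}
L(\bfD)\zeta+d_\alpha\zeta^2=0,\qquad L(\bfk)=2+(\beta-\beta_0)k_1^2+\sec^2\!\tfrac12\alpha\,\frac{k_2^2}{k_1^2}, \label{KP}
\end{equation}
in which $\bfD=-\ii\nabla$ and $d_\alpha=\alpha\cosec\alpha+\frac12\alpha\cot\alpha>0$. The substitution
\begin{equation}
\zeta(x,y)=-\frac1{2d_\alpha}U\bigg(\frac{x}{\sqrt{6(\beta-\beta_0)}},\frac{y\cos\frac12\alpha}{\sqrt{3(\beta-\beta_0)}}\bigg) \label{normalise}
\end{equation}
brings it into the form
\begin{equation}
U_{xxxx}+3(U^2)_{xx}-12\Delta U=0. \label{nKP}
\end{equation}
Our first result concerns the rational `lump' solutions of this equation.

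\begin{theorem}\label{lumps}
For each $k\in{\mathbb N}$ there is a positive polynomial $\tau_k$, with leading part $(x^2+y^2)^{\frac12k(k+1)}$ and $\tau_k(x,y)=\tau_k(-x,y)=\tau_k(x,-y)$, for which the following statements hold.
\begin{itemize}
\item[(i)] The function $U_k=2\partial_x^2\log\tau_k$ solves \eqref{nKP}.
\item[(ii)] The distributional solutions $w\in L^2(\R^2)$ of
\begin{equation}
w_{xxxx}+6(U_kw)_{xx}-12\Delta w=0 \label{lin}
\end{equation}
form a space of dimension $2k$, and all of them are odd. This space contains every continuous solution which vanishes at infinity.
\end{itemize}
\end{theorem}

The lumps themselves go back to Pelinovsky \& Stepanyants \cite{PS} and Galkin, Pelinovsky \& Stepanyants \cite{GPS}; the new assertion is (ii). It was proved for $k=1$ by Liu \& Wei \cite{LW} and for $k=2$ by Liu, Wei \& Yang \cite{LWYb}, in both cases with B\"{a}cklund transformations. The latter authors indicate an inductive approach to larger $k$ and predict a $2k$-dimensional family of lumps, and nondegeneracy for general $k$ is recorded as a conjecture in \cite[Lemma 1.1(iii)]{GW}. (The kernel is described there as the span of the two translation modes. For $k\geq2$ it is larger, but only the absence of even elements is used.)

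We write $\zeta_k^\star$ for the solution of \eqref{KP} obtained from $U_k$ by \eqref{normalise}. For $k(k+1)\leq600$ only one lump has a polynomial $\tau$ of this degree with these symmetries \cite[Theorem 2]{LWYa}, so that $\zeta_1^\star$ and $\zeta_2^\star$ are the functions used in \cite{GW}. Our main result is the following theorem, in which $\|\cdot\|_s$ is the norm of $H^s(\R^2)$ and $H^\infty=\bigcap_sH^s$.

\begin{theorem}\label{main}
Let $|\alpha|<\pi$, $\beta>\bc$ and $k\in{\mathbb N}$. There exists $\varepsilon_k>0$ such that, for $0<\varepsilon<\varepsilon_k$ and $\bfc=(1-\varepsilon^2)\bfc_0$, equations \eqref{B1}--\eqref{B4} have a solution $(\eta_k,\bfu_k)$ with $\eta_k\in H^\infty(\R^2)$ even and $\bfu_k-\bfu^\star\in H^\infty(D_{\eta_k})^3$. Its surface has the form
$$\eta_k(x,y)=\varepsilon^2\zeta_k^\varepsilon(\varepsilon x,\varepsilon^2y),\qquad \|\zeta_k^\varepsilon-\zeta_k^\star\|_s=O(\varepsilon)\quad\mbox{as $\varepsilon\to0$ for every $s\geq0$},$$
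so that in particular $\eta_k(x,y)=\varepsilon^2\zeta_k^\star(\varepsilon x,\varepsilon^2y)+O(\varepsilon^3)$ uniformly on $\R^2$.

For each $n\in{\mathbb N}$ and all sufficiently small $\varepsilon$ the waves $\eta_1,\ldots,\eta_n$ exist at the same velocity, and none is a translate of another.
\end{theorem}

\begin{remark}$ $
\begin{itemize}
\item[(i)] The main theorem of \cite{GW} covers $k=1,2$, $|\alpha|<\frac12\pi$ and large $\beta$ (the sufficient condition given there is $\beta>\beta^\star\coloneqq c_0^2\mathtt{c}'(0)$), with $\eta_k\in H^3(\R^2)$ and error $o(\varepsilon^2)$. The error $O(\varepsilon^3)$ was obtained in \cite{GLLWY} for $\alpha=0$ and the classical lump.
\item[(ii)] We show in Appendix \ref{disprel} that $\bc<\beta^\star$ whenever $\alpha\neq0$, and that $\bc=\beta_0$ for $|\alpha|\leq\frac14\pi$. In particular Bond numbers below $\frac13$ are admitted, since $\beta_0=0.327\ldots$ at $\alpha=\frac14\pi$.
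\item[(iii)] If $|\alpha|<\pi$ and $\beta<\bc$ there are periodic linear waves with velocity \eqref{speed} for all small $\varepsilon$, and if $|\alpha|>\pi$ there are such waves with every nonzero velocity (Proposition \ref{sharp}). Apart from the borderline cases $\beta=\bc$ and $|\alpha|=\pi$, the theorem thus covers the whole nonresonant KP-I regime. We make no claim about solitary waves outside it.
\end{itemize}
\end{remark}

\subsection{Reformulation}

The restriction $|\alpha|<\frac12\pi$ in \cite{GW} stems from the generalised Dirichlet--Neumann operator of Groves \& Horn \cite{GH}, whose symbol develops a pole at larger $|\alpha|$. We avoid this operator and, in the spirit of \cite{LSW}, flatten the velocity field itself. Define $\Sigma\colon D_0\to D_\eta$ by $\Sigma(\bfx,z)=(\bfx,z+(1+z)\eta(\bfx))$ and let
$$\bfb=(1+\eta)(\mathrm{d}\Sigma)^{-1}\,\bfu\circ\Sigma,\qquad \bfw=(\mathrm{d}\Sigma)^{\mathrm T}\,\bfu\circ\Sigma$$
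be the pullbacks of $\bfu$ as a two-form and as a one-form. They are related by $\bfw=(I+Q(\eta))\bfb$, where
\begin{equation}
Q(\eta)=\begin{pmatrix}\dfrac{-\eta I+(1+z)^2\nabla\eta\nabla\eta^{\mathrm T}}{1+\eta}&(1+z)\nabla\eta\\[3mm](1+z)\nabla\eta^{\mathrm T}&\eta\end{pmatrix}. \label{Q}
\end{equation}
Since pullbacks commute with exterior differentiation, \eqref{B1}--\eqref{B3} are equivalent to $\curl\bfw=\alpha\bfb$, $\Div\bfb=0$ in $D_0$ and $b_3=0$ on $\partial D_0$. In terms of $\bfa=\bfb-\bfu^\star$ and $\bfF=Q(\eta)(\bfu^\star+\bfa)$ these equations read
\begin{equation}
\curl(\bfa+\bfF)=\alpha\bfa,\quad \Div\bfa=0\quad\mbox{in $D_0$},\qquad a_3=0\quad\mbox{on $\partial D_0$}. \label{BVP}
\end{equation}

In Section \ref{anal} we solve \eqref{BVP} for an arbitrary field $\bfF$, obtaining linear operators $S$ and $T$ with $\bfa=S\bfF$ and $(\bfa+\bfF)_{\mathrm h}|_{z=0}=T\bfF$. The flow beneath a given surface is then determined by
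\begin{equation}
\bfF(\eta)=(I-Q(\eta)S)^{-1}Q(\eta)\bfu^\star. \label{F}
\end{equation}
At the surface $\bfw_{\mathrm h}=\bfu_{\mathrm h}+u_3\nabla\eta$ equals $\bfc+T\bfF(\eta)$, and \eqref{B3} gives $|\bfu|^2=|\bfw_{\mathrm h}|^2-(\bfw_{\mathrm h}\cdot\nabla\eta)^2/(1+|\nabla\eta|^2)$. The remaining condition \eqref{B4} is therefore $\JJ(\eta)=0$, where
\begin{equation}
\JJ(\eta)=\bfc\cdot T\bfF(\eta)+\tfrac12|T\bfF(\eta)|^2-\frac{\big((\bfc+T\bfF(\eta))\cdot\nabla\eta\big)^2}{2(1+|\nabla\eta|^2)}+\eta-\beta\,\nabla\cdot\frac{\nabla\eta}{(1+|\nabla\eta|^2)^{\frac12}}. \label{J}
\end{equation}

\subsection{Reduction}

From now on we fix $|\alpha|<\pi$ and $\beta>\bc$, and define $\bfc$ by \eqref{speed} with $0<\varepsilon\leq\frac12$. The linear part of $\JJ$ is $g(\bfD)$, whose symbol is positive; we denote the rest by $\JJ_{\geq2}$. Let
$$(I_\varepsilon f)(x,y)=f(\varepsilon x,\varepsilon^2y),\qquad \bfk_\varepsilon=(\varepsilon k_1,\varepsilon^2k_2),\qquad \gamma(\bfk)=\varepsilon g(\bfk)^{-\frac12},\qquad \Gamma_\varepsilon=\gamma(\bfD_\varepsilon),$$
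so that $\gamma(\bfD)I_\varepsilon=I_\varepsilon\Gamma_\varepsilon$. The substitution $\eta=\varepsilon^2I_\varepsilon\Gamma_\varepsilon f$ turns $\JJ(\eta)=0$ into the \emph{reduced equation}
\begin{equation}
f+\KK_\varepsilon(f)=0,\qquad \KK_\varepsilon(f)\coloneqq\varepsilon^{-4}I_\varepsilon^{-1}\gamma(\bfD)\JJ_{\geq2}(\varepsilon^2I_\varepsilon\Gamma_\varepsilon f). \label{red}
\end{equation}
Similarly, $\zeta=\Gamma_0f$ with $\Gamma_0=L(\bfD)^{-\frac12}$ turns \eqref{KP} into
$$f+\KK_0(f)=0,\qquad \KK_0(f)\coloneqq d_\alpha\Gamma_0(\Gamma_0f)^2.$$

We show in Section \ref{derivation} that $\KK_\varepsilon-\KK_0=O(\varepsilon)$. Section \ref{lumpsec}, which is independent of the hydrodynamics, contains the proof of Theorem \ref{lumps}, and Theorem \ref{main} is deduced in Section \ref{existence}. The scheme of comparing inverse symbols uniformly and then perturbing within a symmetry class is that of Friesecke \& Pego \cite{FP}, Stefanov \& Wright \cite{SW}, Groves \cite{G} and \cite{GW}. By placing half of the inverse symbol on each side of the nonlinearity we dispense with the frequency splitting used in \cite{GW} and retain a full power of $\varepsilon$.

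\subsection{Function spaces}

Fix an integer $s\geq4$. For $j=-1,0,1$ let $\ZZ_j$ be the complex space $H^{s+j}(\R^2)$ with the scaled norm defined by
$$\nn I_\varepsilon f\nn_j=\|\langle\bfk_\varepsilon\rangle^j\langle\bfk\rangle^s\hat f\|_{L^2},\qquad \langle\cdot\rangle=(1+|\cdot|^2)^{\frac12},$$
and let $\VV=L^2((-1,0),\ZZ_0)^3$. Thus $I_\varepsilon\colon H^s(\R^2)\to\ZZ_0$ is an isometry which respects products. By Plancherel's theorem a Fourier multiplier, scalar or operator-valued, whose symbol is bounded by $C\langle\bfk\rangle^{i-j}$ has norm at most $C$ from $\ZZ_i$ to $\ZZ_j$. Constants implied by $\lesssim$, $\simeq$ and $O(\cdot)$ never depend upon $\varepsilon$.

\begin{proposition}\label{algebra}
The estimate $\nn f_1f_2\nn_j\lesssim\nn f_1\nn_j\nn f_2\nn_j$ holds for $j=-1,0$.
\end{proposition}
{\bf Proof.} By Peetre's inequality the weight $\omega(\bfk)=\langle\bfk_\varepsilon\rangle^j\langle\bfk\rangle^s$ satisfies $\omega(\bfk+\bfk')\lesssim\omega(\bfk)\langle\bfk'\rangle$ for $|\bfk'|\leq|\bfk|$. Now use Young's inequality and $\|\langle\bfk\rangle\hat f\|_{L^1}\lesssim\|f\|_3\leq\|\omega\hat f\|_{L^2}$.\qed

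We write each $\bfk$ with $k_1\neq0$ as $\kappa(\cos\vartheta,\sin\vartheta)$ with $\kappa\in\R\setminus\{0\}$ and $|\vartheta|<\frac12\pi$, and measure its distance from the long-wave limit by
$$\varrho(\bfk)=(\kappa^2+\sin^2\!\vartheta)^{\frac12}.$$

\section{Analyticity}\label{anal}

\subsection{The boundary-value problem}

\begin{lemma}\label{ST}
For each $\bfF\in\VV$ the problem \eqref{BVP} has a unique weak solution $\bfa\in\VV$. The operators $S$ and $T$ are Fourier multipliers, and their symbols, which act on $L^2(-1,0)^3$, satisfy
$$\|S(\bfk)\|\lesssim1,\qquad \|T(\bfk)\|\lesssim\langle\bfk\rangle,\qquad \|S(\bfk)-S_0\|+\|T(\bfk)-T_0\|\lesssim\varrho(\bfk)$$
for certain operators $S_0$, $T_0$ which do not depend upon $\bfk$. The third component of $S_0$ vanishes.
\end{lemma}
{\bf Proof.} Take the Fourier transform in $\bfx$ and use components with respect to the frame $\bfe=(\cos\vartheta,\sin\vartheta,0)$, $\bfe'=(-\sin\vartheta,\cos\vartheta,0)$, $\bfe_3$. With $h_j=a_j+F_j$ the equations become
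\begin{equation}
-\partial_zh_2=\alpha a_1,\qquad \partial_zh_1-\ii\kappa h_3=\alpha a_2,\qquad \ii\kappa h_2=\alpha a_3,\qquad \ii\kappa a_1+\partial_za_3=0, \label{ODEs}
\end{equation}
with $a_3=0$ at $z=-1,0$. For $\kappa\neq0$ they hold if and only if
\begin{equation}
a_1=\phi_z,\qquad a_2=-\alpha\phi-F_2,\qquad a_3=-\ii\kappa\phi, \label{a}
\end{equation}
where $\phi\in H_0^1(-1,0)$ satisfies
\begin{equation}
\partial_z(\phi_z+F_1)=(\kappa^2-\alpha^2)\phi-\alpha F_2+\ii\kappa F_3. \label{phi}
\end{equation}
Poincar\'{e}'s inequality gives
$$\int_{-1}^0\big(|\phi_z|^2+(\kappa^2-\alpha^2)|\phi|^2\big)\dd z\geq\Big(1-\frac{\alpha^2}{\pi^2}\Big)\|\phi_z\|_{L^2}^2+\kappa^2\|\phi\|_{L^2}^2.$$
By the Lax--Milgram lemma \eqref{phi} therefore has a unique solution for every $\kappa\in\R$, and $\|\phi_z\|_{L^2}+\langle\kappa\rangle\|\phi\|_{L^2}\lesssim\|\bfF\|_{L^2}$. This is the estimate for $S$. Equation \eqref{phi} also shows that $\|h_1\|_{H^1}\lesssim\langle\kappa\rangle\|\bfF\|_{L^2}$, and since $h_2(0)=0$ we obtain the estimate for $T(\bfk)\bfF=h_1(0)\bfe_{\mathrm h}$.

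Formulae \eqref{a} and \eqref{phi} define operators which depend smoothly upon $(\kappa,\vartheta)\in\R^2$ in the operator norm. Let $S_0$, $T_0$ be their values at $(0,0)$. The last estimate follows from the mean-value theorem for $|\kappa|\leq1$ and from the first two estimates for $|\kappa|\geq1$.\qed

In particular $S\colon\VV\to\VV$ and $T\colon\VV\to\ZZ_{-1}^2$ are bounded uniformly in $\varepsilon$. We extend \eqref{J} to complex $\eta$ by reading $|\bfv|^2$ as $\bfv\cdot\bfv$.

\begin{theorem}\label{analytic}
There exists $M>0$, independent of $\varepsilon$, with the following properties.
\begin{itemize}
\item[(i)] The maps $\bfF$ and $\JJ$ are analytic from $\{\eta\in\ZZ_1\colon\nn\eta\nn_1<M\}$ to $\VV$ and $\ZZ_{-1}$ respectively, and are bounded uniformly in $\varepsilon$. They commute with horizontal translations, and $\JJ(\eta)$ is real and even if $\eta$ is.
\item[(ii)] If $\eta\in H^\infty(\R^2)$ is real with $\nn\eta\nn_1<M$ and $\JJ(\eta)=0$, then \eqref{B1}--\eqref{B4} have a solution $(\eta,\bfu)$ with $\bfu-\bfu^\star\in H^\infty(D_\eta)^3$.
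\end{itemize}
\end{theorem}
{\bf Proof.} (i) The entries of $Q(\eta)$ are power series without constant term in $\eta,\eta_x,\eta_y\in\ZZ_0$, with coefficients which are quadratic polynomials in $z$. By Proposition \ref{algebra} the operator $Q(\eta)$ on $\VV$ and the field $Q(\eta)\bfu^\star\in\VV$ are analytic in $\eta$ and of size $O(\nn\eta\nn_1)$ when $M$ is small. Hence \eqref{F} is given by a Neumann series, and the assertion for $\JJ$ follows from Proposition \ref{algebra} and the boundedness of $\nabla\colon\ZZ_0\to\ZZ_{-1}^2$. Problem \eqref{BVP} is invariant under translations, complex conjugation and the map $(\bfv_{\mathrm h},v_3)(\bfx,z)\mapsto(\bfv_{\mathrm h},-v_3)(-\bfx,z)$ on vector fields. The last of these fixes $\bfu^\star$ and commutes with $Q(\eta)$ for even $\eta$, so that the symmetry properties follow from uniqueness.

(ii) We may assume that $\|\eta\|_\infty<\frac12$. The map $\bft\mapsto\bfF(\eta(\cdot+\bft))=\bfF(\eta)(\cdot+\bft)$ is smooth from $\R^2$ to $\VV$, so that all horizontal derivatives of $\bfF$ and $\bfa=S\bfF$ lie in $L^2(D_0)$. Equations \eqref{BVP} express $\partial_z(\bfa+\bfF)_{\mathrm h}$ and $\partial_za_3$ in terms of $\bfa$, $\bfF$ and their horizontal derivatives. Furthermore $\bfa+\bfF=(I+Q)\bfa+Q\bfu^\star$ and the upper left block of $I+Q$ is uniformly positive definite, so that $\bfa$ and $\bfF$ are as regular as $(\bfa+\bfF)_{\mathrm h}$ and $a_3$. Induction on the number of vertical derivatives gives $\bfa\in H^\infty(D_0)^3$, and $\bfu\circ\Sigma=(1+\eta)^{-1}\mathrm{d}\Sigma\,(\bfu^\star+\bfa)$ defines the required field.\qed

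\subsection{Taylor expansions}

Let $Q_j$, $\bfF^j$ and $\JJ_j$ be the terms of degree $j$ in the Taylor series of $Q$, $\bfF$ and $\JJ$ at $\eta=0$. From \eqref{Q}, \eqref{F} and \eqref{J} we find that
$$Q_1=\begin{pmatrix}-\eta I&(1+z)\nabla\eta\\(1+z)\nabla\eta^{\mathrm T}&\eta\end{pmatrix},\qquad Q_2=\begin{pmatrix}\eta^2I+(1+z)^2\nabla\eta\nabla\eta^{\mathrm T}&0\\0&0\end{pmatrix}$$
and
\begin{equation}
\bfF^1=Q_1\bfu^\star,\qquad \bfF^2=Q_2\bfu^\star+Q_1S\bfF^1,\qquad \JJ_2(\eta)=\bfc\cdot T\bfF^2+\tfrac12|T\bfF^1|^2-\tfrac12(\bfc\cdot\nabla\eta)^2. \label{J2}
\end{equation}
Theorem \ref{analytic}(i) and Cauchy's estimates show that the higher-order terms satisfy
\begin{equation}
\nn\JJ_{\geq3}(\eta)\nn_{-1}\lesssim\nn\eta\nn_1^3,\qquad \nn\eta\nn_1\leq\tfrac12M. \label{J3}
\end{equation}

\begin{lemma}\label{coefficients}
We have that $\JJ_1(\eta)=g(\bfD)\eta$ and
\begin{equation}
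\bfc\cdot T_0(\bfu^\star+S_0\bfu^\star)+\tfrac12|T_0\bfu^\star|^2=(1-\varepsilon^2)^2d_\alpha. \label{d}
\end{equation}
\end{lemma}
{\bf Proof.} In the frame used above $\bfu^\star=(p,q,0)$ with $p_z=\alpha q$, $q_z=-\alpha p$, and the transform of $\bfF^1$ is $(-p,-q,\ii\kappa(1+z)p)\hat\eta$. The solution of \eqref{phi} is $\phi=((1+z)p-p(0)\chi)\hat\eta$, where $\chi_{zz}=(\kappa^2-\alpha^2)\chi$, $\chi(-1)=0$, $\chi(0)=1$. Since $\chi_z(0)=\mathtt{c}(\kappa^2)$, it follows that
$$h_1(0)=\big(\alpha q(0)-\mathtt{c}(\kappa^2)p(0)\big)\hat\eta.$$
The transform of $\JJ_1(\eta)$ is $p(0)h_1(0)+(1+\beta\kappa^2)\hat\eta$, and this equals $g\hat\eta$ because $(p(0),q(0))=\pm|\bfc|(\cos\varphi,-\sin\varphi)$.

By homogeneity and continuity it suffices to prove \eqref{d} for $\varepsilon=0$ and $\alpha\neq0$, in which case $\bfu^\star=c_0(\cos\alpha(z+\frac12),-\sin\alpha(z+\frac12),0)$. For small $t\in\R$ let $\bfF\in L^2(-1,0)^3$ solve $\bfF=-\frac{t}{1+t}(\bfu^\star+S_0\bfF)$. Then $\bfF=-t\bfu^\star+t^2(\bfu^\star+S_0\bfu^\star)+O(t^3)$, so that the left-hand side of \eqref{d} is the coefficient of $t^2$ in $\frac12|\bfc+T_0\bfF|^2$. Put $\bfb=\bfu^\star+S_0\bfF$ and $\bfw=\bfb+\bfF=\bfb/(1+t)$. By \eqref{a} and \eqref{phi} with $\kappa=\vartheta=0$,
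$$\partial_zw_1=\alpha(1+t)w_2,\qquad \partial_zw_2=-\alpha(1+t)w_1,\qquad w_2=u_2^\star\ \mbox{ at $z=-1,0$},$$
whence
$$\bfw_{\mathrm h}=\frac{c_0\sin\frac12\alpha}{\sin\frac12\alpha(1+t)}\big(\cos\alpha(1+t)(z+\tfrac12),-\sin\alpha(1+t)(z+\tfrac12)\big).$$
Since $\bfc+T_0\bfF=\bfw_{\mathrm h}(0)$, the coefficient in question is $\frac18c_0^2\alpha^2(1+3\cot^2\frac12\alpha)=d_\alpha$.\qed

\section{Derivation of the reduced equation}\label{derivation}

We now compare \eqref{red} with its formal limit, beginning with the multipliers.

\begin{proposition}\label{symbols}
The estimates
$$\langle\bfk\rangle\gamma(\bfk)\lesssim1,\qquad \varrho(\bfk)\gamma(\bfk)\lesssim\varepsilon,\qquad |\gamma(\bfk_\varepsilon)-L(\bfk)^{-\frac12}|\lesssim\varepsilon$$
hold for all $\bfk$ with $k_1\neq0$.
\end{proposition}
{\bf Proof.} According to Proposition \ref{gbounds} we have $g\simeq(\varepsilon+\varrho)^2$, which gives the first two estimates. Let
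$$g_{\mathrm{KP}}(\bfk)=2\varepsilon^2+(\beta-\beta_0)k_1^2+\sec^2\!\tfrac12\alpha\,\frac{k_2^2}{k_1^2},$$
so that $g_{\mathrm{KP}}(\bfk_\varepsilon)=\varepsilon^2L(\bfk)$; the third estimate states that $g^{-1/2}-g_{\mathrm{KP}}^{-1/2}$ is bounded. Where $\varrho\geq\frac12$ both terms are bounded. Where $\varrho\leq\frac12$ we have $g\simeq g_{\mathrm{KP}}\simeq(\varepsilon+\varrho)^2$ and, again by Proposition \ref{gbounds}, $|g-g_{\mathrm{KP}}|\lesssim(\varepsilon+\varrho)^3$, so that the mean-value theorem applies.\qed

\begin{theorem}\label{approx}
Let $R>0$. For sufficiently small $\varepsilon$ the map $\KK_\varepsilon$ is analytic from the ball $\|f\|_s<R$ into $H^s(\R^2)$, commutes with translations, preserves real even functions and satisfies
$$\|\KK_\varepsilon(f)-\KK_0(f)\|_s+\|\mathrm{d}\KK_\varepsilon[f]-\mathrm{d}\KK_0[f]\|_{H^s\to H^s}\lesssim\varepsilon.$$
\end{theorem}
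{\bf Proof.} Take a complex function $f$ with $\|f\|_s<R+1$ and put $\tilde\eta=\gamma(\bfD)I_\varepsilon f$. By Proposition \ref{symbols} the operator $\gamma(\bfD)$ is uniformly bounded $\ZZ_{-1}\to\ZZ_0$ and $\ZZ_0\to\ZZ_1$, and
$$\nn\tilde\eta\nn_1\lesssim1,\qquad \nn\varrho(\bfD)\tilde\eta\nn_0+\nn\nabla\tilde\eta\nn_0\lesssim\varepsilon.$$
The qualitative assertions follow from Theorem \ref{analytic}(i), because $\gamma$ is real and even. Moreover \eqref{J3} shows that
$$I_\varepsilon\KK_\varepsilon(f)=\gamma(\bfD)\JJ_2(\tilde\eta)+O(\varepsilon^2)\quad\mbox{in $\ZZ_0$}.$$
Evaluating \eqref{J2} at $\tilde\eta$ and using Proposition \ref{algebra} and Lemma \ref{ST}, we find successively that
$$\bfF^1=-\tilde\eta\bfu^\star+O(\varepsilon),\qquad S\bfF^1=-\tilde\eta S_0\bfu^\star+O(\varepsilon),\qquad \bfF^2=\tilde\eta^2(\bfu^\star+S_0\bfu^\star)+O(\varepsilon)$$
in $\VV$ (recall that $\bfu^\star$ and $S_0\bfu^\star$ are horizontal), and that $T\bfF^1=-\tilde\eta T_0\bfu^\star+O(\varepsilon)$ in $\ZZ_{-1}^2$. Since $\gamma(\bfk)\|T(\bfk)-T_0\|\lesssim\varepsilon$, we also have $\gamma(\bfD)T\bfF^2=\gamma(\bfD)T_0\bfF^2+O(\varepsilon)$ in $\ZZ_0^2$. It now follows from \eqref{J2} and \eqref{d} that $\gamma(\bfD)\JJ_2(\tilde\eta)=d_\alpha\gamma(\bfD)\tilde\eta^2+O(\varepsilon)$ in $\ZZ_0$, that is
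$$\KK_\varepsilon(f)=d_\alpha\Gamma_\varepsilon(\Gamma_\varepsilon f)^2+O(\varepsilon)\quad\mbox{in $H^s(\R^2)$}.$$
By the last estimate in Proposition \ref{symbols} we may replace $\Gamma_\varepsilon$ by $\Gamma_0$. This proves the bound for $\KK_\varepsilon-\KK_0$ on the ball of radius $R+1$, and Cauchy's estimate yields the bound for its derivative on the ball of radius $R$.\qed

\section{Nondegeneracy of the lumps}\label{lumpsec}

In this section we prove Theorem \ref{lumps}. We first construct the lump together with the eigenfunctions of its Lax pair. Products of these eigenfunctions turn out to be complete up to finitely many rational functions, which forces every $L^2$ solution of \eqref{lin} to be rational. A second family of products then restricts its rate of decay, and with it its parity. Throughout we fix $k\in{\mathbb N}$, write $N=\frac12k(k+1)$ and, there being no vertical coordinate, let $z=x+\ii y$.

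\subsection{Construction}

We use Krichever's method \cite{K}, in which an eigenfunction is characterised by linear conditions in the spectral parameter; the local conditions are those attached to the rational solutions of the KdV equation (see Segal \& Wilson \cite{SeW}). Let
$$\xi(\bfx,\lambda)=\lambda x+\tfrac12\ii\lambda^2y,\qquad P(\lambda)=\lambda^3-3\lambda,$$
and let $\lambda=\nu(t)=1+t+O(t^2)$ be the local inverse of $t=(\lambda-1)\sqrt{(\lambda+2)/3}$. Its Taylor coefficients are real and $P(\pm\nu(t))=\pm(3t^2-2)$.

Let $W$ be the space of germs at $t=0$ of the form $t^{-k}f_1(t^2)+t^{k+1}f_2(t^2)$ with $f_1$, $f_2$ holomorphic. A germ with a pole of order at most $k$ lies in $W$ precisely when the coefficients of
\begin{equation}
t^{-k+1},\ t^{-k+3},\ \ldots,\ t^{k-1} \label{gaps}
\end{equation}
in its Laurent series vanish. A product of two elements of $W$ contains no negative odd powers of $t$ and hence has no residue. We call a holomorphic function $\psi$ on ${\mathbb C}\setminus\{\pm1\}$ \emph{admissible} if both germs
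$$\psi^\pm(t)\coloneqq\nu'(t)^{\frac12}\psi(\pm\nu(t))$$
belong to $W$. If $\psi$ is admissible then so are $P(\lambda)\psi(\lambda)$, $\psi(-\lambda)$ and $\overline{\psi(\bar\lambda)}$. The change of variable $\lambda=\pm\nu(t)$ shows that
\begin{equation}
\mbox{a product of two admissible functions has zero residue at $\lambda=1$ and at $\lambda=-1$.} \label{res}
\end{equation}

\begin{proposition}\label{vanish}
If $\bfx\in\R^2$, $r$ is rational with $r(\infty)=0$ and $\ee^{\xi(\bfx,\cdot)}r$ is admissible, then $r=0$.
\end{proposition}
{\bf Proof.} The function $\ee^{-\xi(\bfx,\lambda)}\overline{r(-\bar\lambda)}$ is also admissible. The rational function $r(\lambda)\overline{r(-\bar\lambda)}$ is therefore free of residues, and it is $O(\lambda^{-2})$ at infinity. Its integral along the imaginary axis, where it equals $|r|^2$, thus vanishes.\qed

Consider
\begin{equation}
\psi(\bfx,\lambda)=\ee^{\xi(\bfx,\lambda)}r(\bfx,\lambda),\qquad r(\bfx,\lambda)=1+\sum_\pm\sum_{j=1}^k\frac{a_j^\pm(\bfx)}{(\pm\lambda-1)^j}. \label{psi}
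\end{equation}
The requirement that the powers \eqref{gaps} are absent from $\ee^{-\xi(\bfx,\pm1)}\psi^\pm$ is a system of $2k$ linear equations for the $a_j^\pm$ whose coefficients are polynomials in $\bfx$. By Proposition \ref{vanish} its determinant $\tau$ has no zeros in $\R^2$. There is thus exactly one admissible function \eqref{psi}, which we henceforth denote by $\psi$, and each $\tau a_j^\pm$ is a polynomial.

Its behaviour for large $|\bfx|$ is governed by the classical solution
$$B(\sigma)=\ee^\sigma\sum_{j=0}^k\frac{(k+j)!}{j!\,(k-j)!}(-2\sigma)^{-j}$$
of the Riccati--Bessel equation $B''=(1+k(k+1)\sigma^{-2})B$. The Laurent coefficients of $B$ satisfy $(n+k)(n-k-1)B_n=B_{n-2}$ and $B_{-k-1}=0$, so that $B\in W$.

\begin{lemma}\label{far}
Let $z_\pm=\pm x+\ii y$. As $|\bfx|\to\infty$,
$$\ee^{-\xi(\bfx,\pm1)}\psi^\pm(\bfx,\sigma/z_\pm)\to B(\sigma)$$
uniformly on $|\sigma|=1$, and $|\bfx|^{-2N}\tau(\bfx)$ tends to a nonzero constant.
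\end{lemma}
{\bf Proof.} Write $a_j^\pm=b_j^\pm z_\pm^{-j}$ in \eqref{psi}, regarding the $b_j^\pm$ as unknowns. Since $\xi(\bfx,\pm\nu(t))-\xi(\bfx,\pm1)=z_\pm t+O(|\bfx||t|^2)$, we have
$$\ee^{-\xi(\bfx,\pm1)}\psi^\pm(\bfx,\sigma/z_\pm)=\ee^\sigma\Big(1+\sum_{j=1}^kb_j^\pm\sigma^{-j}\Big)+O\Big(\frac{1+|b^+|+|b^-|}{|\bfx|}\Big)$$
on $|\sigma|=1$. By Cauchy's formula for the Laurent coefficients in $\sigma$, the linear system for $(b^+,b^-)$ converges to two copies of the system which expresses that $\ee^\sigma(1+\sum b_j\sigma^{-j})\in W$.

This limiting system is nonsingular. Indeed, suppose that $\tilde B=\ee^\sigma(b_j\sigma^{-j}+\cdots+b_k\sigma^{-k})$ lies in $W$, where $j\geq1$ and $b_j\neq0$. Then $\sigma\tilde B'(\sigma)$ and $\sigma^{2j-2}\tilde B(-\sigma)$ lie in $W$, but their product has residue $(-1)^jb_j^2\neq0$. The unique solution is therefore given by $B$, which proves the first assertion. The exponents in \eqref{gaps} sum to zero, so that the rescaled system has determinant $(z_+z_-)^{-N}\tau=(-1)^N|\bfx|^{-2N}\tau$. This proves the second.\qed

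We multiply $\tau$ by a constant to make its leading part $(x^2+y^2)^N$. Let $\RR$ be the algebra of quotients of complex polynomials by powers of $\tau$. A nonzero $p\in\RR$ has a \emph{degree} $d$, the difference between the degrees of its numerator and denominator, and a \emph{principal part} $p_0$, the quotient of their leading parts. The function $p_0$ is homogeneous of degree $d$ and smooth away from the origin, and the derivatives of $p-p_0$ of order $j\geq0$ are $O(|\bfx|^{d-1-j})$ at infinity. In particular $U\coloneqq2\partial_x(\tau_x/\tau)$ has degree $-2$ and belongs to $H^\infty(\R^2)$. Define
$$\LL p=p_{xxxx}+6(Up_x)_x-12\Delta p.$$
This operator is formally symmetric, and $w=p_x$ solves \eqref{lin} (with $U_k=U$) if and only if $\partial_x\LL p=0$.

\begin{lemma}\label{lax}$ $
\begin{itemize}
\item[(i)] The polynomial $\tau$ is positive with $\tau(x,y)=\tau(-x,y)=\tau(x,-y)$, and $U$ solves \eqref{nKP}.
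\item[(ii)] For all $\lambda,\mu\neq\pm1$ the product $q=\psi(\bfx,\lambda)\psi(-\bfx,\mu)$ satisfies
\begin{equation}
\LL q=4\big(P(\lambda)-P(\mu)\big)q_x. \label{squared}
\end{equation}
\end{itemize}
\end{lemma}
{\bf Proof.} (i) Expand $r=1+r_1\lambda^{-1}+r_2\lambda^{-2}+\cdots$ at infinity. After a constant affine change of unknowns we can write $r=(\lambda^2-1)^{-k}(\lambda^{2k}+\sum_{j<2k}e_j\lambda^j)$, so that $r_1=e_{2k-1}$. The conditions for admissibility become
$$\partial_x^{2k}f_i+\sum_{j<2k}e_j\partial_x^jf_i=0,\qquad i=1,\ldots,2k,$$
where the $f_i$ are the coefficients of the powers \eqref{gaps} in $((\lambda^2-1)^{-k}\ee^\xi)^\pm$. The determinant of this system is the Wronskian of the $f_i$, which is therefore a constant multiple of $\ee^{k(\xi(\bfx,1)+\xi(\bfx,-1))}\tau=\ee^{\ii ky}\tau$. Abel's formula yields
$$r_1=-\tau_x/\tau,\qquad U=-2r_{1x}.$$
By uniqueness $r(x,y,\lambda)=r(-x,y,-\lambda)=\overline{r(x,-y,\bar\lambda)}$, while \eqref{res} applied to $\psi(\bfx,\lambda)\psi(-\bfx,\lambda)$ gives $r_1(\bfx)+r_1(-\bfx)=0$. Hence $r_1$ is real, odd in $x$ and even in $y$. Since $\tau$ is monic of degree $2N$ in $x$ it is determined by $\tau_x/\tau$. It is thus real and even in each variable, and positive because it has no zeros.

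Put $V=4\ii r_{1y}$. We claim that
\begin{equation}
-2\ii\psi_y=\psi_{xx}+U\psi,\qquad P(\lambda)\psi=\psi_{xxx}+(\tfrac32U-3)\psi_x+\tfrac34(U_x+V)\psi. \label{pair}
\end{equation}
In each case the difference between the two sides is admissible and equals $\ee^\xi$ times a rational function of $\lambda$, so that by Proposition \ref{vanish} it suffices to check that this function vanishes at infinity. For the first equation it is $-2\ii r_y-2\lambda r_x-r_{xx}-Ur=O(\lambda^{-1})$. Its coefficient of $\lambda^{-1}$ then gives $2r_{2x}+Ur_1=\frac12(U_x-V)$. For the second equation the function is
$$(3r_{1x}+\tfrac32U)\lambda+\big(3r_{2x}+3r_{1xx}+\tfrac32Ur_1+\tfrac34(U_x+V)\big)+O(\lambda^{-1}),$$
and both brackets vanish. Using $V_x=-2\ii U_y$ one finds that the commutator of $-2\ii\partial_y-\partial_x^2-U$ with the third-order operator in \eqref{pair} is multiplication by $\frac14(U_{xxx}+6UU_x-12U_x-6\ii V_y)$. It annihilates $\psi$ and is therefore zero, and differentiating in $x$ we obtain \eqref{nKP}.

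(ii) Since $U$ and $V$ are even, $\psi^*=\psi(-\bfx,\mu)$ satisfies
$$2\ii\psi_y^*=\psi_{xx}^*+U\psi^*,\qquad -P(\mu)\psi^*=\psi_{xxx}^*+(\tfrac32U-3)\psi_x^*+\tfrac34(U_x-V)\psi^*.$$
With $J=\psi_x\psi^*-\psi\psi_x^*$ and $G=\psi_x\psi_x^*$ it follows that
$$-2\ii q_y=J_x,\qquad -2\ii J_y=q_{xxx}-4G_x+2U_xq,\qquad (P(\lambda)-P(\mu))q=(q_{xx}-3G+\tfrac32Uq-3q)_x.$$
Eliminating $G$ gives $4(P(\lambda)-P(\mu))q+6\ii J_y=q_{xxx}+6Uq_x-12q_x$, and eliminating $J$ gives \eqref{squared}.\qed

Theorem \ref{lumps}(i) thus holds with $\tau_k=\tau$. (For $k=1$ the construction gives $\tau=x^2+y^2+\frac14$.)

\subsection{Completeness}

Completeness of squared eigenfunctions is a classical tool in one space dimension (Kaup \cite{Ka}, Sachs \cite{S}); here we give a direct proof of the two-dimensional statement that we need. The formulae
$$k_1=l-m,\qquad k_2=-\tfrac12(l^2-m^2)$$
define a diffeomorphism from $\{(l,m)\in\R^2\colon l\neq m\}$ onto $\{k_1\neq0\}$ with $\mathrm{d}\bfk=|k_1|\dd l\dd m$. Set
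\begin{equation}
q(\bfx,\bfk)=\psi(\bfx,\ii l)\psi(-\bfx,\ii m)=\ee^{\ii\bfk\cdot\bfx}\Big(1+\sum_j\omega_j(\bfk)\rho_j(\bfx)\Big). \label{q}
\end{equation}
By \eqref{psi} and the proof of Lemma \ref{far} the sum can be taken to be finite, with bounded functions $\rho_j\in\RR$ and smooth functions $\omega_j$ on $\{k_1\neq0\}$ such that $|\omega_j|\lesssim\langle l\rangle^{-1}+\langle m\rangle^{-1}$. Plancherel's theorem shows that
$$(\TT f)(\bfk)=\int_{\R^2}f(\bfx)q(-\bfx,\bfk)\dd\bfx$$
extends to a bounded operator on $L^2(\R^2)$.

\begin{proposition}\label{orth}
Every solution $w\in L^2(\R^2)$ of \eqref{lin} satisfies $\TT w=0$.
\end{proposition}
{\bf Proof.} We have $(k_1^4+12|\bfk|^2)\hat w=6k_1^2\widehat{Uw}$ with $\widehat{Uw}\in L^2\cap L^\infty$. Hence $\hat p=\hat w/(\ii k_1)$ belongs to $L^1+L^2$ and defines a tempered distribution $p$ with $p_x=w$ and $\LL p=0$. For $h\in C_0^\infty(\{k_1\neq0\})$ the function $\Phi_h(\bfx)=\int h(\bfk)q(-\bfx,\bfk)\dd\bfk$ is of Schwartz class by \eqref{q}. According to \eqref{squared} it satisfies $\LL\Phi_h=\partial_x\Phi_{\Omega h}$, where $\Omega=4(P(\ii m)-P(\ii l))$, so that
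$$0=\langle p,\LL\Phi_h\rangle=-\int w\,\Phi_{\Omega h}\dd\bfx=-\int\Omega h\,\TT w\dd\bfk.$$
Since $P(\ii l)=-\ii(l^3+3l)$ is injective, $\Omega$ has no zeros in $\{k_1\neq0\}$, and the result follows.\qed

\begin{lemma}\label{complete}
There is a finite-dimensional subspace $E$ of $\RR$ such that $\ker\TT\subseteq\partial_xE$.
\end{lemma}
{\bf Proof.} \emph{Step 1: an algebraic identity.} For $\bfx,\bfx'\in\R^2$ let $\theta(\lambda)=\xi(\bfx-\bfx',\lambda)$ and $\rho(\lambda)=r(\bfx,\lambda)r(-\bfx',\lambda)$. If $R=(\lambda\mp1)^{-j}$ with $j\geq1$, then $R'+\theta'R$ has a pole at $\pm1$ with leading term $-j(\lambda\mp1)^{-j-1}$ and no other poles. Since $\theta'=x-x'+\ii\lambda(y-y')$, its value at infinity is finite, and zero if $y=y'$. Subtracting multiples of these functions from $\rho$, starting with the poles of highest order, we arrive at
$$\rho=R'+\theta'R+A+\frac{A_+}{\lambda-1}+\frac{A_-}{\lambda+1}.$$
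Here $R$ is a linear combination of the $(\lambda\mp1)^{-j}$, its coefficients and $A$, $A_\pm$ are polynomials in $(\bfx,\bfx')$ divided by $\tau(\bfx)\tau(\bfx')$, and $A=1$ when $y=y'$. By \eqref{res} the function $\ee^\theta\rho$ has no residues, so that $A_\pm=0$. Thus
$$\psi(\bfx,\lambda)\psi(-\bfx',\lambda)=\partial_\lambda(R\ee^\theta)+A\ee^\theta,\qquad \psi(\bfx',\mu)\psi(-\bfx,\mu)=\tilde\rho\ee^{-\theta}=\partial_\mu(\tilde R\ee^{-\theta})+\tilde A\ee^{-\theta},$$
where a tilde indicates that $\bfx$ and $\bfx'$ are interchanged. Multiplying these formulae at $\lambda=\ii l$, $\mu=\ii m$ yields
\begin{equation}
q(\bfx,\bfk)q(-\bfx',\bfk)=G_0\ee^{\ii\bfk\cdot(\bfx-\bfx')}+\partial_l\big(G_1\ee^{\ii\bfk\cdot(\bfx-\bfx')}\big)+\partial_m\big(G_2\ee^{\ii\bfk\cdot(\bfx-\bfx')}\big) \label{identity}
\end{equation}
with $G_0=A\tilde A$, $G_1=-\ii R(\ii l)\tilde\rho(\ii m)$ and $G_2=-\ii A\tilde R(\ii m)$. We choose a finite-dimensional space $E\subseteq\RR$ which contains the functions $\rho_j$ in \eqref{q} and, for all $\bfx'$, $l$, $m$, the functions $G_1$ and $G_2$ of $\bfx$.

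\emph{Step 2: test functions.} Let $\varphi\in C_0^\infty(\R^2)$ satisfy
\begin{equation}
\int\varphi_x\,e\dd\bfx=0\quad\mbox{for all $e\in E$}, \label{moments}
\end{equation}
and set $h(\bfk)=k_1^{-1}\int\varphi_x(\bfx)q(\bfx,\bfk)\dd\bfx$. We claim that $h\in L^2(\R^2)$. The first term in \eqref{q} contributes a Schwartz function. Each integral $\int\varphi_x\rho_j\ee^{\ii\bfk\cdot\bfx}\dd\bfx$ is a Schwartz function which vanishes at $\bfk=\bfzero$ by \eqref{moments}, and is hence $O(|\bfk|\langle\bfk\rangle^{-3})$. Furthermore
$$\frac{|\bfk|}{|k_1|}|\omega_j(\bfk)|\lesssim\langle\tfrac12(l+m)\rangle\big(\langle l\rangle^{-1}+\langle m\rangle^{-1}\big)\lesssim\langle k_1\rangle,$$
so that $|h|\lesssim\langle\bfk\rangle^{-2}$.

\emph{Step 3: inversion.} We show that
\begin{equation}
\int h\,\TT f\dd\bfk=-4\pi^2\ii\int\varphi f\dd\bfx \label{inversion}
\end{equation}
for all $f\in L^2(\R^2)$. By Step 2 and density we may assume that $f\in C_0^\infty(\R^2)$. Integrating \eqref{identity} against $\varphi_x(\bfx)f(\bfx')$ gives
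$$k_1h\,\TT f=I_0+\partial_lI_1+\partial_mI_2,\qquad I_j\coloneqq\iint\varphi_x(\bfx)f(\bfx')G_j\ee^{\ii\bfk\cdot(\bfx-\bfx')}\dd\bfx\dd\bfx'.$$
The functions $I_1$, $I_2$ are smooth in $(l,m)\in\R^2$, and by \eqref{moments} they vanish on the diagonal $l=m$, where $\bfk=\bfzero$. Two integrations by parts in $x$ show that
$$|I_1|\lesssim\langle l\rangle^{-1}\langle l-m\rangle^{-2},\qquad |I_2|\lesssim\langle m\rangle^{-1}\langle l-m\rangle^{-2}.$$
Now integrate over the square $|l|,|m|\leq K$ with respect to $\sgn(l-m)\dd l\dd m=k_1^{-1}\dd\bfk$. The terms $\partial_lI_1$ and $\partial_mI_2$ contribute nothing from the diagonal and $O(K^{-1})$ from the edges, so that
$$\int_{\Pi_K}h\,\TT f\dd\bfk=\int_{\Pi_K}\frac{I_0(\bfk)}{k_1}\dd\bfk+O(K^{-1}),\qquad \Pi_K=\Big\{\tfrac12|k_1|+\Big|\frac{k_2}{k_1}\Big|\leq K\Big\}.$$

Since $G_0$ does not depend upon $l$ or $m$, we have $I_0(\bfk)=\int H(\bft)\ee^{\ii\bfk\cdot\bft}\dd\bft$, where
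$$H(\bft)=\int\varphi_x(\bfx'+\bft)f(\bfx')G_0(\bfx'+\bft,\bfx')\dd\bfx'$$
belongs to $C_0^\infty(\R^2)$. The sets $\Pi_K$ are symmetric in $k_1$ and exhaust $\{k_1\neq0\}$. Replacing $I_0$ by its odd part in $k_1$ and letting $K\to\infty$, we find by dominated convergence that
$$\int h\,\TT f\dd\bfk=\mathrm{p.v.}\!\int\frac{I_0(\bfk)}{k_1}\dd\bfk=2\pi^2\ii\int_\R\sgn(t_1)H(t_1,0)\dd t_1.$$
Finally $G_0=1$ when $y=y'$, so that $H(t_1,0)=\partial_{t_1}\int\varphi(x'+t_1,y')f(\bfx')\dd\bfx'$, and \eqref{inversion} follows.

If $\TT f=0$, then by \eqref{inversion} the functional $\varphi\mapsto\int\varphi f$ on $C_0^\infty(\R^2)$ vanishes on the common kernel of the functionals $\varphi\mapsto\int\varphi e_x$, where $e$ runs through a basis of $E$. It is therefore a linear combination of them.\qed

\begin{corollary}\label{rational}
Every nonzero solution $w\in L^2(\R^2)$ of \eqref{lin} has the form $w=p_x$, where $p\in\RR$ has negative degree and $\LL p=0$.
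\end{corollary}
{\bf Proof.} By Proposition \ref{orth} and Lemma \ref{complete} we have $w=p_x$ with $p\in\RR$, and $w$ has degree at most $-2$ because it is square integrable. If $p$ has degree $d\geq0$, its principal part is therefore independent of $x$ and hence a multiple of $y^d$, which we subtract from $p$. After finitely many steps the degree is negative. The function $\LL p$ is then independent of $x$ and vanishes at infinity, so that it is zero.\qed

\subsection{The kernel}

\begin{lemma}\label{special}
Suppose that $n\in\{-2k,-2k+2,\ldots,-2\}$ or $n\in{\mathbb N}\setminus\{2,4,\ldots,2k\}$. There exists $q_n\in\RR$ with principal part $z^n$ such that $\LL q_n=0$.
\end{lemma}
{\bf Proof.} Since $P(\nu(t))=P(\nu(-t))$, equation \eqref{squared} shows that $\LL$ annihilates $\psi^+(\bfx,t)\psi^+(-\bfx,-t)$, and hence the coefficient $\tilde q_n(\bfx)$ of $t^n$ in its Laurent series. The factors $\ee^{\xi(\pm\bfx,1)}$ cancel, so that $\tilde q_n\in\RR$. Setting $t=\sigma/z$ and applying Lemma \ref{far} at $\bfx$ and $-\bfx$, we find that $z^{-n}\tilde q_n\to C_n$ as $|\bfx|\to\infty$, where $B(\sigma)^2=\sum C_n\sigma^n$. It remains to show that $C_n\neq0$ for the stated values of $n$.

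From $B''=vB$ it follows that $(B^2)'''=4v(B^2)'+2v'B^2$, which for $v=1+k(k+1)\sigma^{-2}$ means that
$$(n-1)(n+2k)(n-2k-2)C_n=4(n-2)C_{n-2}.$$
Since $C_{-2k}\neq0$, this recursion shows that $C_{-2k+2},\ldots,C_{-2}$ are nonzero. If $C_n=0$ for an odd $n\geq1$ or an even $n\geq2k+2$, it gives $C_{n+2}=C_{n+4}=\cdots=0$. Then $B(\sigma)^2+(-1)^nB(-\sigma)^2$ is a Laurent polynomial, which is impossible because it grows like $\ee^{2\sigma}$ as $\sigma\to\infty$.\qed

\begin{lemma}\label{degree}
Suppose that $p\in\RR\setminus\{0\}$ has degree $-n<0$ and $\LL p=0$. Then $n\in\{2,4,\ldots,2k\}$, and the principal part of $p$ is a linear combination of $z^{-n}$ and $\bar z^{-n}$.
\end{lemma}
{\bf Proof.} Since $U$ has degree $-2$ we have $\LL p=-12\Delta p_0+O(|\bfx|^{-n-3})$. Hence $p_0$ is harmonic, and $p_0=Az^{-n}+A'\bar z^{-n}$ for some constants $A$, $A'$. Suppose that $n\notin\{2,4,\ldots,2k\}$ and apply Green's formula to $p$ and $q_n$ on the disc $|\bfx|<K$. The boundary terms arising from $\partial_x^4$ and $\partial_xU\partial_x$ are $O(K^{-2})$, so that
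$$0=\int_{|\bfx|<K}(q_n\LL p-p\LL q_n)\dd\bfx=-12\oint_{|\bfx|=K}\big(q_n\partial_{|\bfx|}p-p\,\partial_{|\bfx|}q_n\big)+O(K^{-2})=48\pi nA+O(K^{-1}).$$
Thus $A=0$. Using $\bar q_n$ instead of $q_n$ we find that $A'=0$, which contradicts $p_0\neq0$.\qed

\noindent{\bf Proof of Theorem \ref{lumps}(ii).} Let $X$ be the space of solutions $p\in\RR$ of $\LL p=0$ which vanish at infinity. It contains the $2k$ linearly independent functions $q_{-2j}$, $\bar q_{-2j}$, $j=1,\ldots,k$. By Lemma \ref{degree} the degree of any nonzero element of $X$ can be lowered by subtracting a combination of them, and no nonzero element has degree below $-2k$. They therefore form a basis. The map $\partial_x$ is injective on $X$, and by Corollary \ref{rational} its image is the space of $L^2$ solutions of \eqref{lin}, which thus has dimension $2k$.

Since $\tau$ is even, the odd part of any $p\in X$ also lies in $X$. If it were nonzero its degree would be odd, contrary to Lemma \ref{degree}. Hence $p$ is even and $p_x$ is odd.

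Finally, let $w$ be a continuous solution of \eqref{lin} which vanishes at infinity. Then $Uw\in L^2(\R^2)$, so that $\tilde w=6D_1^2(D_1^4+12|\bfD|^2)^{-1}(Uw)$ lies in $L^2(\R^2)$. The Fourier transform of $w-\tilde w$ is supported at the origin, so that $w-\tilde w$ is a polynomial, which can only be zero.\qed

\section{Solution of the reduced equation}\label{existence}

Fix $k\in{\mathbb N}$ and let $H_{\mathrm e}^s$ be the space of real even functions in $H^s(\R^2)$. Since $L(\bfk)\gtrsim\langle\bfk\rangle$, the operator $\Gamma_0$ maps $H^r(\R^2)$ continuously into $H^{r+\frac12}(\R^2)$ for every $r$. The lump $\zeta_k^\star\in H^\infty(\R^2)$ satisfies $\zeta_k^\star=-d_\alpha\Gamma_0^2(\zeta_k^\star)^2$, so that $f^\star=-d_\alpha\Gamma_0(\zeta_k^\star)^2\in H_{\mathrm e}^s$ satisfies
$$\Gamma_0f^\star=\zeta_k^\star,\qquad f^\star+\KK_0(f^\star)=0.$$

\begin{lemma}\label{iso}
The operator ${\mathcal A}=I+\mathrm{d}\KK_0[f^\star]=I+2d_\alpha\Gamma_0(\zeta_k^\star\Gamma_0\,\cdot)$ is an isomorphism of $H_{\mathrm e}^s$.
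\end{lemma}
{\bf Proof.} Multiplication by $\zeta_k^\star$ is compact $H^{s+\frac12}(\R^2)\to H^s(\R^2)$, by Rellich's theorem and the decay of $\zeta_k^\star$ and its derivatives. Hence ${\mathcal A}$ is a compact perturbation of the identity. If ${\mathcal A}f=0$, then $\Gamma_0f$ is transformed by \eqref{normalise} into an even $L^2$ solution of \eqref{lin}. It vanishes by Theorem \ref{lumps}(ii), and so does $f$.\qed

\begin{theorem}\label{solve}
There exists $\delta>0$ such that, for all sufficiently small $\varepsilon$, equation \eqref{red} has exactly one solution $f^\varepsilon\in H_{\mathrm e}^s$ with $\|f^\varepsilon-f^\star\|_s\leq\delta$. It belongs to $H^\infty(\R^2)$ and satisfies $\|f^\varepsilon-f^\star\|_s\lesssim\varepsilon$.
\end{theorem}
{\bf Proof.} Solutions are the fixed points of $f\mapsto f-{\mathcal A}^{-1}(f+\KK_\varepsilon(f))$. By Theorem \ref{approx} this map moves $f^\star$ by $O(\varepsilon)$, and its derivative ${\mathcal A}^{-1}(\mathrm{d}\KK_0[f^\star]-\mathrm{d}\KK_\varepsilon[f])$ has norm $O(\delta+\varepsilon)$ on the closed ball of radius $\delta$ about $f^\star$. For small $\delta$ and $\varepsilon$ it is a contraction of this ball with constant $\frac12$, which gives existence, uniqueness and the estimate.

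For the regularity we use the familiar device of differentiating with respect to translations: $f$ belongs to $H^{s+j}(\R^2)$ if and only if $\bft\mapsto f(\cdot+\bft)$ is of class $C^j$ near $\bft=\bfzero$ with values in $H^s(\R^2)$. By Theorem \ref{approx} the map $\GG=I+\KK_\varepsilon-\KK_0$ is, for small $\varepsilon$, an analytic diffeomorphism near $f^\varepsilon$ in $H^s(\R^2)$, and
$$\GG(f^\varepsilon(\cdot+\bft))=-\KK_0(f^\varepsilon)(\cdot+\bft).$$
If $f^\varepsilon\in H^{s+j}(\R^2)$ then $\KK_0(f^\varepsilon)\in H^{s+j+1}(\R^2)$, so that the right-hand side is of class $C^{j+1}$ in $\bft$. Applying $\GG^{-1}$ we find that $f^\varepsilon\in H^{s+j+1}(\R^2)$, and the result follows by induction.\qed

\noindent{\bf Proof of Theorem \ref{main}.} Apply Theorem \ref{solve} with $s=4$ and set
$$\zeta_k^\varepsilon=\Gamma_\varepsilon f^\varepsilon,\qquad \eta_k=\varepsilon^2I_\varepsilon\zeta_k^\varepsilon.$$
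The function $\eta_k\in H^\infty(\R^2)$ is real and even, with $\nn\eta_k\nn_1\lesssim\varepsilon^2$ and $\JJ(\eta_k)=0$, so that Theorem \ref{analytic}(ii) provides the velocity field. Given an integer $s>4$, the solution supplied by Theorem \ref{solve} for that value of $s$ coincides with $f^\varepsilon$ for small $\varepsilon$, by uniqueness in $H_{\mathrm e}^4$. Proposition \ref{symbols} therefore shows that
$$\|\zeta_k^\varepsilon-\zeta_k^\star\|_s\leq\|\Gamma_\varepsilon(f^\varepsilon-f^\star)\|_s+\|(\Gamma_\varepsilon-\Gamma_0)f^\star\|_s=O(\varepsilon)$$
for every $s$, and the uniform estimate follows by Sobolev embedding.

The lumps $U_k$ are distinct and nonzero, since their principal parts are $k(k+1)\partial_x^2\log(x^2+y^2)$. The same is thus true of $\eta_1,\ldots,\eta_n$ for small $\varepsilon$. If one of them were a nontrivial translate of another it would have two centres of symmetry and hence be periodic, which is impossible for a nonzero function in $L^2(\R^2)$.\qed

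\appendix
\section{Dispersion relation}\label{disprel}

For $|\alpha|<\pi$ the series \eqref{c} shows that $\mathtt{c}$ is smooth, increasing and concave on $[0,\infty)$, and that $\mathtt{c}'(0)\geq\frac13$ increases with $|\alpha|$. Explicitly,
$$\mathtt{c}(0)=\alpha\cot\alpha,\qquad \mathtt{c}'(0)=\tfrac12\Big(\cosec^2\!\alpha-\frac{\cot\alpha}\alpha\Big),\qquad \beta_0=c_0^2\cos^2\!\tfrac12\alpha\ \mathtt{c}'(0)=\frac{\sin\alpha}\alpha\,\mathtt{c}'(0).$$

\begin{proposition}\label{gbounds}
Suppose that $|\alpha|<\pi$, $\beta>\bc$ and $\bfc$ is given by \eqref{speed} with $0<\varepsilon\leq\frac12$. Then $g\simeq(\varepsilon+\varrho)^2$, and $|g-g_{\mathrm{KP}}|\lesssim(\varepsilon+\varrho)^3$ where $\varrho\leq\frac12$.
\end{proposition}
{\bf Proof.} Let $g_0$ be the function \eqref{g} with $\bfc=\bfc_0$, so that
\begin{equation}
g=(1-\varepsilon^2)^2g_0+(2\varepsilon^2-\varepsilon^4)(1+\beta\kappa^2). \label{gg0}
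\end{equation}
Here $\varphi=\vartheta+\frac12\alpha$ modulo $\pi$, and
$$\mathtt{c}(0)\cos^2\!\varphi+\alpha\sin\varphi\cos\varphi=\frac\alpha{\sin\alpha}\cos(\vartheta+\tfrac12\alpha)\cos(\vartheta-\tfrac12\alpha)=\frac{1-\sec^2\!\frac12\alpha\,\sin^2\!\vartheta}{c_0^2}.$$
It follows that
$$g_0=\sec^2\!\tfrac12\alpha\,\sin^2\!\vartheta+\beta\kappa^2-c_0^2\big(\mathtt{c}(\kappa^2)-\mathtt{c}(0)\big)\cos^2(\vartheta+\tfrac12\alpha).$$
Since $0\leq\mathtt{c}(\kappa^2)-\mathtt{c}(0)\leq\mathtt{c}'(0)\kappa^2$ we have $\sin^2\!\vartheta-\beta^\star\kappa^2\leq g_0\lesssim\varrho^2$, while $g_0\geq(\beta-\bc)\kappa^2$ by \eqref{betac}. A convex combination of the two lower bounds gives $g_0\simeq\varrho^2$. Taylor's theorem shows that
$$g_0=(\beta-\beta_0)\kappa^2\cos^2\!\vartheta+\sec^2\!\tfrac12\alpha\,\tan^2\!\vartheta+O(\varrho^3)$$
for $\varrho\leq\frac12$, and both assertions now follow from \eqref{gg0}.\qed

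\begin{proposition}\label{sharp}$ $
\begin{itemize}
\item[(i)] If $0<|\alpha|<\pi$ then $\bc<\beta^\star$, and if $|\alpha|\leq\frac14\pi$ then $\bc=\beta_0$.
\item[(ii)] The function $g$ has a zero $\bfk\neq\bfzero$ if $|\alpha|<\pi$, $\beta<\bc$ and $\bfc$ is given by \eqref{speed} with small $\varepsilon$, and also if $|\alpha|>\pi$ and $\bfc\neq\bfzero$.
\end{itemize}
\end{proposition}
{\bf Proof.} (i) The quotient in \eqref{betac} is the mean value of $c_0^2\Lambda'$ over $[0,\mu]$. It is continuous on $[0,\infty)$ and tends to zero at infinity, so that it attains its supremum. For $\alpha\neq0$ we have $\Lambda'(\mu)<\mathtt{c}'(\mu)\leq\mathtt{c}'(0)$, whence $\bc<\beta^\star$.

The identity $\bc=\beta_0$ means that $\Lambda\leq\Lambda_1\coloneqq c_0^{-2}(1+\beta_0\mu)$. Since $\mathtt{c}=\Lambda-\alpha^2/(4\Lambda)$, this is equivalent to $\mathtt{c}\leq\Lambda_1-\alpha^2/(4\Lambda_1)$. The two sides have the same tangent at $\mu=0$; subtracting it and using \eqref{c}, we obtain the condition
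$$\sum_{n=1}^\infty\frac{2n^2\pi^2}{(n^2\pi^2-\alpha^2)^2(n^2\pi^2-\alpha^2+\mu)}\geq\frac{\alpha^2c_0^2\beta_0^2}{4(1+\beta_0\mu)}.$$
For $|\alpha|\leq\frac14\pi$ we have $\beta_0\geq\frac2{3\pi}>\pi^{-2}$, so that the first term in the sum is at least $2\pi^{-4}(1+\beta_0\mu)^{-1}$. The condition therefore holds if $\alpha^2c_0^2\beta_0^2\leq8\pi^{-4}$. The quantity $\alpha^2c_0^2\beta_0^2=c_0^2\,\mathtt{c}'(0)^2\sin^2\!\alpha$ increases with $|\alpha|$ in this range, and at $\alpha=\frac14\pi$ it equals $\frac4\pi(\sqrt2-1)(1-\frac2\pi)^2<0.07<8\pi^{-4}$.

(ii) Since $g>0$ when $\bfk$ is perpendicular to $\bfc$, it suffices to find a circle $|\bfk|^2=\mu$ on which the minimum $1+\beta\mu-|\bfc|^2\Lambda(\mu)$ of $g$ is negative. In the first case one exists by \eqref{betac}. In the second case one exists because $\Lambda(\mu)\geq\mathtt{c}(\mu)\to\infty$ as $\mu\uparrow\alpha^2-\pi^2$.\qed

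\end{document}
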